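\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\RR{\mathbf{R}}
\def\ZZ{\mathbf{Z}}
\newcommand\cF{\mathcal{F}}
\newcommand\cG{\mathcal{G}}
\def\del{\partial}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\id}{id}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\title{Total foliations in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Any $k$ pointwise independent, transversely oriented hyperplane fields on a closed oriented manifold can be deformed simultaneously into $k$ pointwise independent smooth foliations.

In particular, every closed parallelizable manifold, for instance the seven-sphere, admits a total foliation in each homotopy class of framings.
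\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}

Let $M$ be a closed oriented manifold of dimension $n$. All objects are of class $C^\infty$, and all hyperplane fields are transversely oriented. A $k$-tuple $(\xi^i)_{i=1}^k$ of hyperplane fields is \emph{independent} if $\bigcap_i\xi^i$ has codimension $k$ at every point. Homotopies are taken through independent tuples. An independent $n$-tuple is a \emph{total plane field}, and it is a \emph{total foliation} if all its members are integrable.

A single hyperplane field is always homotopic to a foliation. This was proved by Wood \cite{Wo} for $n=3$ and by Thurston \cite{Th3} in general. In dimension three, Hardorp \cite{Ha} constructed a total foliation on every closed oriented manifold, and Asaoka, Dufraine and Noda \cite{ADN} realized every homotopy class. In higher dimensions there are special constructions, such as Silberstein's on the product of a stably parallelizable manifold with a circle \cite{Si}. We know of no published general existence theorem on closed manifolds when $k\geq2$ and $n\geq4$. We solve the problem for all $k$ and $n$.

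\begin{thm}\label{thm:main}
Every independent $k$-tuple of hyperplane fields on a closed oriented manifold is homotopic to an independent $k$-tuple of foliations.
\end{thm}

The case $k=n$ extends the theorems of Hardorp and of Asaoka, Dufraine and Noda to all dimensions.

\begin{cor}
A closed manifold admits a total foliation if and only if it is parallelizable. In that case every total plane field is homotopic to a total foliation. In particular, $S^7$ and all compact Lie groups admit total foliations.
\end{cor}

The \emph{span} of $M$ is the maximal number of pointwise independent vector fields on it. Adams \cite{Ad} computed it for spheres.

\begin{cor}
The maximal number of independent codimension-one foliations on a closed oriented manifold equals its span. On $S^n$, where $n+1$ is an odd multiple of $2^{4a+b}$ and $0\leq b\leq3$, this number is $8a+2^b-1$.
\end{cor}

It is essential that all members of the tuple may move. Tamura and Sato \cite{TS} found foliations which have a transverse plane field but no transverse foliation. When one foliation of dimension at least two is fixed, Meigniez \cite{Me2} proved an $h$-principle for foliations that are complementary to it except along certain hypersurfaces. If both may move and their tangent bundles are trivial, no exceptional set is needed. Indeed, applying Theorem~\ref{thm:main} to a framing adapted to a splitting gives the following.

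\begin{cor}\label{cor:split}
On a closed manifold, every splitting $TM=E_1\oplus\dots\oplus E_r$ into trivial subbundles is homotopic to a splitting all of whose partial sums are integrable.
\end{cor}

\begin{question}
For which splittings with non-trivial summands does the conclusion of Corollary~\ref{cor:split} hold?
\end{question}

\subsection{Outline of proofs}

By Reeb stability, the coordinate foliations of a cube of dimension at least three cannot be changed in an essential way relative to the boundary. The proof therefore has a local part and a global part.

In Section~\ref{sec:fissures} we construct total foliations with singularities of codimension two, called \emph{fissures}. Along a fissure just one of the foliations is undefined, and it has monodromy around the fissure. For a single foliation these are the holes of Thurston \cite{Th3}, in the form used by Meigniez \cite{Me1,Me2}. We take the name from \cite{Me2}.

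In Section~\ref{sec:removal} we remove a fissure when it can be made invariant along a circle which carries small, rapidly oscillating holonomy. There are two cases. The first factors the monodromy into rotations and then turbularizes; its model is \cite[Section 3.2]{ADN}. The second uses a folded map in the sense of Eliashberg \cite{El}. It also uses Thurston's idea of absorbing commutators in a level surface of positive genus, while holonomy along a circle removes the resulting singularities \cite{Th3,Me1}. In both cases the new tool is Lemma~\ref{lem:transverse}, which produces hypersurfaces transverse to the holonomy.

Section~\ref{sec:construction} produces the circles. This requires joining prescribed transverse sets by tubes of orbits. The main point is that the problem for sets of a given dimension reduces to the same problem for their faces, and hence to points (Lemma~\ref{lem:derived}). Points are joined inside a solid torus which almost every orbit meets. We build it from plates placed as in Wilson's theorem \cite{Wi}. Building it creates more fissures, which are removed together with the original ones.

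\section{Total foliations with fissures}\label{sec:fissures}

\subsection{Conventions and quoted results}

Put $I=[-1,1]$ and $S^1=\RR/\ZZ$. We write $\Op(A)$ for a neighborhood of $A$, which may shrink during a proof. A \emph{coframe} is a trivialization of the cotangent bundle. We use three classical results, besides Thurston's theorem for $k=1$.

\begin{itemize}
\item[(A)] \emph{Holonomic approximation} \cite[Chapter 3]{EM}. Suppose we are given finitely many $1$-forms and a compact polyhedron of positive codimension. After a $C^0$-small isotopy of the polyhedron, there are functions near it whose differentials are as $C^0$-close to the forms as we wish.
\item[(B)] \emph{Immersion theory} \cite{Hi,Ph,EM}. The differential is a weak homotopy equivalence from immersions $S^{d-1}\to\RR^d$ to bundle monomorphisms. Also, let $A$ be a compact polyhedron in a compact $d$-manifold $W$, with $\del W\subset A$ and $W\setminus A$ connected. If a coframe of $W$ is the differential of an immersion near $A$, then it is homotopic relative to $A$ to a coframe which is the differential of an immersion outside a ball in $W\setminus A$, extending the given immersion.
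\item[(C)] The group of compactly supported diffeomorphisms of $\RR$ is perfect, and the group of orientation preserving diffeomorphisms of $S^1$ is simple \cite{Th1,Ba}.
\end{itemize}

Let $(\cF^i)_{i=1}^n$ be a total foliation. We denote by $L^i$ the line field $\bigcap_{j\neq i}T\cF^j$, oriented by the transverse orientation of $\cF^i$. A \emph{chart} is an embedding of an open subset of $\RR^n$ in which $dx_i$ defines $\cF^i$, with its transverse orientation, for every $i$. When one coordinate is singled out, we write it last in $\RR^{n-1}\times\RR$.

A \emph{diagonal diffeomorphism} of $\RR^d$ is a product of increasing diffeomorphisms of $\RR$. A \emph{diagonal vector field} has the form $v=\sum_m v_m(x_m)\del_m$. A \emph{box} is a product of compact intervals and points, and a \emph{cubical set} is a finite union of boxes.

A \emph{modification} replaces a total plane field by one which is homotopic to it through a compactly supported homotopy. For example, we may replace the $i$-th member, on a compact set, by any hyperplane field positively transverse to $L^i$.

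\subsection{Cuts, fissures and tubes}

Let $J$ be a compact interval and $\varphi$ a diffeomorphism supported in $\Int J$. Put $\varphi_s=(1-\beta(s))\id+\beta(s)\varphi$, where $\beta:[0,1]\to[0,1]$ equals $0$ near $0$ and $1$ near $1$. The curves $s\mapsto(s,\varphi_s(t))$ define a foliation of $S^1\times J$.

Let $U$ be an $(n-1)$-manifold with a total foliation, usually an open subset of $\RR^{n-1}$. Let $Y\subset U$ be a compact polyhedron of codimension two, and let $a:U\setminus Y\to S^1$ be smooth. We denote by $\cF_{a,\varphi}$ the pull-back of the above foliation by $a\times\id$. It is transverse to the factor $J$, and it extends horizontally to the complement of $Y\times\supp\varphi$ in $U\times J$.

\begin{dfn}
A \emph{fissured total foliation} is a total foliation outside finitely many disjoint sets $Y\times\supp\varphi$, called \emph{fissures}, of the following form. Near $Y\times J$, one member $\cF^i$ is $\cF_{a,\varphi}$ and the others are pulled back from $U$. We call $i$ the \emph{type} and $Y$ the \emph{core} of the fissure.
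\end{dfn}

In a thin neighborhood of each fissure, replace $T\cF^i$ by a smooth hyperplane field transverse to $J$. The result is a total plane field, unique up to homotopy. Homotopy classes and modifications of fissured total foliations are understood in this sense. Replacing $(Y,a)$ by $(Y',a')$, where $a'=a$ outside a compact subset of $U$, is a modification. In particular, near $Y$ we may give $a$ any form in its homotopy class.

Suppose that $U\times J$ carries the product total foliation. Let $P\subset U$ be a compact, transversely oriented, piecewise smooth hypersurface with boundary $Y$. Choose a thin \emph{lens} along $P$, pinched at $Y$. Let $a$ vanish outside the lens and increase from $0$ to $1$ across it. Replacing the horizontal foliation $\cF^i$ by $\cF_{a,\varphi}$ is a modification, which we call a \emph{cut of type $i$} along $P\times J$. It changes the $J$-coordinate of a leaf crossing the lens by $\varphi$. On $U\setminus P$, the map $a$ lifts to a real function which vanishes outside the lens. Hence:
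\begin{itemize}
\item[($*$)] Off $P\times J$, the old and new total foliations are isomorphic by a diffeomorphism which is the identity outside the lens.
\end{itemize}

\begin{dfn}
Write $\RR^{n-1}=\RR^p\times\RR^q$ with coordinates $(w,z)$, where $p,q\geq1$.
\begin{enumerate}
\item A \emph{corner fissure} has core $\del I^p\times\del I^q$, and $a$ is the function of a cut along $\del I^p\times I^q$ whose lens lies in $I^p\times I^q$. It has \emph{top caps} if its coordinates extend, as an embedding, by charts around the boxes $\{w\}\times I^q\times\{\max J\}$ for all vertices $w$ of $I^p$. \emph{Bottom caps} are defined in the same way. The fissure is \emph{capped} if it has both.
\item A \emph{box fissure} has core $\del I^{n-2}\times\{0\}$, and $a$ is the function of a cut along $I^{n-2}\times\{0\}$. We require that its coordinates extend in the same way around the two \emph{caps} $I^{n-2}\times\{0\}\times\del J$.
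\end{enumerate}
The union of $Y\times J$ and the caps is the \emph{body} of the fissure. Distinct fissures are required to have disjoint bodies.
\end{dfn}

The coordinates exist only near the body; the whole hypersurface $P\times J$ need not be present. A capped corner fissure with $p=1$ is a pair of box fissures.

\begin{dfn}
Let $K\subset\RR^{n-1}$ be a cubical set, and single out the coordinate $x_j$. A \emph{gate} of direction $j$ is a chart $\psi$ defined on $\Op(K\times\{0\})$. We also call $\psi(K\times\{0\})$ the gate. Let $h$ be a diagonal diffeomorphism preserving $K$. A \emph{tube with holonomy $h$} from $\psi$ to a gate $\psi'$ is a chart $\Psi$ on $\Op(K\times[0,1])$ such that
\[
\Psi(y,t)=\psi(y,t)\ \text{ near }K\times\{0\},\qquad
\Psi(y,t)=\psi'(h(y),t-1)\ \text{ near }K\times\{1\}.
\]
\end{dfn}

\subsection{Maps of balls}

A \emph{hole} of a map $G$ between $d$-dimensional spaces is an embedded $Q\times[0,1]$, with $Q$ a cube in $\RR^{d-1}$, on which $G(x,t)=(x,h(x,t))$ and $\del_th>0$ near the boundary. Any coordinate of $\RR^d$ may be the one singled out.

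\begin{lemma}\label{lem:ball}
Let $d\geq3$, and let $\omega$ be a coframe on $D^d$ which near the boundary is the differential of an immersion $G$ into $\RR^d$. Then $G$ has an extension to $D^d$, and there is an annulus $S^{d-1}\times[0,1]\subset\Int D^d$, with the following properties. The map $G$ is an immersion outside the open annulus and on each sphere $S^{d-1}\times\{t\}$. A coframe which agrees with $dG$ outside the annulus and on the tangent spaces of the spheres is homotopic to $\omega$ relative to $\del D^d$. Moreover, we can arrange either one of the following.
\begin{enumerate}
\item The singular set consists of finitely many of the spheres. Near each of them, $G(y,t)=e(y,\pm(t-t_0)^2)$ for an immersion $e$ of $S^{d-1}\times\Op(0)$.
\item $G$ is an immersion outside finitely many disjoint holes, whose slices $Q\times\{t\}$ lie in the spheres.
\end{enumerate}
\end{lemma}

\begin{proof}
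Homotope $\omega$ to the differential of an embedding on a small concentric ball. On the remaining annulus, $\omega$ restricts to a path of monomorphisms $TS^{d-1}\to\RR^d$. By (B), this path is homotopic relative to its ends to the differential of a regular homotopy $G_t$. This gives the first assertions. They persist under deformations of the path $G_t$ and under reparametrizations of the spheres by an isotopy.

Divide $[0,1]$ into short intervals. On each of them, after reparametrization, we can write
\[
G_t=G_*+u_t\nu,\qquad \nu=\sum_s\rho_s\epsilon_s\del_{i(s)} .
\]
Here $G_*$ is a fixed immersion, $u_t$ is a $C^1$-small function, $(\rho_s)$ is a partition of unity, and $\epsilon_s=\pm1$. Each $\rho_s$ is supported well inside a disc to which $\epsilon_s\del_{i(s)}$ is positively transverse, and which projects along $\del_{i(s)}$ diffeomorphically onto a cube. Let $u^-$ and $u^+$ be the ends of the path $u_t$. By convexity we may replace it by any path of small functions with these ends.

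For (1), take a small constant $c>|u^\pm|$. Let the path increase from $u^-$ to $c$, decrease to $-c$, and increase to $u^+$, with quadratic turning points.

For (2), add the functions $\rho_s(u^+-u^-)$ one at a time, keeping the path stationary near the switching times. Then push $G_t$ a distance $\eta t$ along its positive unit normal, where $\eta>0$ is small, and shrink the inner ball accordingly. The resulting map is an immersion near the switching times. During the $s$-th move it is also an immersion outside $\supp\rho_s$. The projection along $\del_{i(s)}$, together with $\epsilon_st$, gives the coordinates of a hole containing the singular points of this move.

In both cases the pieces are immersions of the same orientation at their junctions, so the junctions can be smoothed.
\end{proof}

\subsection{From holes to capped fissures}

\begin{lemma}\label{lem:hole}
Let $Q\subset\RR^{n-1}$ be a cube, and let $h$ be a function near the boundary of $Q\times[0,1]$ with $\del_th>0$. Then the foliation $\ker dh$ extends to a foliation positively transverse to $\del_t$, outside finitely many corner fissures with top caps.
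\end{lemma}

\begin{proof}
For functions $f,g$ on $Q$ with $f<g$ near $\del Q$, write $f\prec g$ if the conclusion holds when $h(\cdot,0)=f$ and $h(\cdot,1)=g$. Two such germs $h$ differ by a diffeomorphism of $Q\times[0,1]$ preserving each fiber. Hence $\prec$ is well defined and transitive. Clearly $f<g$ implies $f\prec g$.

We first show that $f\prec g$ if there are disjoint boxes $\Lambda\cong I^p\times I^q$ in $\Int Q$, with $p+q=n-1$, and numbers $b_-<b_+$ for each box, such that
\begin{enumerate}
\item $f<g$ outside the interiors of the boxes;
\item $f<b_+$ and $g>b_-$ on $\Lambda$;
\item $f<b_-$ on $I^p\times\del I^q$, and $g>b_+$ on $\del I^p\times I^q$.
\end{enumerate}
Choose $\varphi\leq\id$, supported in $]b_-,b_+[$, with $\varphi\circ f<g$ on $\Lambda$. Cut $Q\times\RR$ along $\del I^p\times I^q\times[b_-,b_+]$, using a thin lens inside $\Lambda$ across which $a$ increases inward. On $\Int\Lambda$, lift $a$ to a function with values in $[0,1]$ which equals $1$ off the lens. Put $\tilde f(x)=\varphi_{a(x)}(f(x))$ there, and $\tilde f=f$ outside the open boxes.

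By (1)--(3), $\tilde f$ is smooth and $\tilde f<g$. Near the graphs of $\tilde f$ and $g$, the foliation has first integrals which restrict to $f$ and $g$. The region between the graphs contains the fissures and their top caps. Hence $f\prec g$. No fissure appears if $p=0$ or $q=0$.

Now let $f,g$ be arbitrary. Take compact neighborhoods $C_{-1},\dots,C_{n-1}$ of $\{f\geq g\}$ in $\Int Q$ with $C_q\subset\Int C_{q-1}$. Take $\eta>0$ with $f+n\eta<g$ outside $C_{n-1}$, and constants $b_{-1}<\dots<b_{n-1}$ below the minima of $f$ and $g$. Rescale $Q$ so that $f$ oscillates by less than $\eta$ on unit cubes, and so that a unit cube meeting $C_q$ lies in $C_{q-1}$. Fix
\[
0<s_0<r_1<s_1<\dots<s_{n-1}<r_n<1/2 .
\]
A \emph{$q$-box} is a product, in any order, of $q$ intervals $[m-r_q,m+r_q]$ and $p=n-1-q$ intervals $[m+s_q,m+1-s_q]$, with various $m\in\ZZ$. Distinct $q$-boxes are disjoint. Let $W_q$ be the closed set of points having at most $q$ coordinates at distance less than $r_{q+1}$ from $\ZZ$, and put $W_{-1}=\emptyset$. Then $W_q\setminus W_{q-1}$ is covered by the open $q$-boxes. Their faces $I^p\times\del I^q$ lie in $W_{q-1}$, and their faces $\del I^p\times I^q$ miss $W_q$.

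Starting from $f_{-1}=f$, we construct functions with
\[
f_{q-1}\prec f_q,\qquad f_q<f+(q+1)\eta,\qquad f_q<b_q\ \text{ on }W_q\cap C_q .
\]
Use the $q$-boxes $\Lambda$ meeting $C_q$, with $b_-=b_{q-1}$ and
\[
\max_\Lambda f+q\eta<b_+<\min_\Lambda f+(q+1)\eta .
\]
The conditions in (2) and (3) on $f_{q-1}$ hold by induction. The conditions on $f_q$ are strict upper and lower bounds on closed sets. They are compatible at each point by the preceding paragraph, so a partition of unity gives $f_q$. Since $W_{n-1}$ is the whole space, $f_{n-1}<g$. Thus $f\prec g$.
\end{proof}

\begin{lemma}\label{lem:caps}
A corner fissure with top caps can be given bottom caps by cuts near its body. These cuts create only capped corner fissures.
\end{lemma}

\begin{proof}
Take $J=[0,1]$, a small $\eta>0$ with $\supp\varphi\subset\,]0,1-2\eta[$, and $\rho<1$ close to $1$. Let $w$ be a vertex of $I^p$ and $V\subset\RR^p$ a small cube centered at $w$. Near $V\times\del(\rho I^q)$, the map $a$ has a real lift. Hence there is a chart around
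\[
V\times\del(\rho I^q)\times[-\eta,1-\eta]
\]
which agrees with the given coordinates at heights outside $\supp\varphi$. In this chart, cut along this hypersurface so that a leaf moving inward passes from height $0$ to height $1-2\eta$.

The new fissure is a corner fissure with the roles of $w$ and $z$ exchanged. It is capped, since its caps lie in the top and bottom of the hypersurface. The cube $\{w\}\times\rho I^q\times\{1-2\eta\}$ exists, since it is close to a top cap. Through the lens it now continues to $\{w\}\times\del I^q\times\{0\}$, and so it forms a bottom cap. This cap misses the top cap and the body of the new fissure. Repeat the construction at every vertex.
\end{proof}

\section{Removal of fissures}\label{sec:removal}

\subsection{Transverse hypersurfaces}

We use turbularization in the following form.

\begin{lemma}\label{lem:turb}
Let $H$ be a closed manifold, and let $r$ be the second coordinate on $H\times[-2,2]$. Suppose that closed $1$-forms $\omega_\pm$ on $\{\pm r\geq1\}$ are positive on $\del_r$. Then there is a foliation, positively transverse to $\del_r$, which is defined by $\omega_\pm$ near $r=\pm2$.
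\end{lemma}

\begin{proof}
Write $\omega_+=\alpha+df$, where $\alpha$ is a closed form on $H$. Change $f$ away from $r=2$, keeping $\del_rf>0$, so that $f=r-C$ near $r=1$ for a large constant $C$. Continue over $0\leq r\leq1$ by the integrable form $dr+\beta(r)\alpha$. The other side is symmetric.
\end{proof}

\begin{dfn}
A diagonal vector field $v$ is \emph{$\delta$-fine} on a set $N\subset\RR^d$ if, on the $m$-th projection of $N$, we have $|v_m|<\delta$ and $v_m$ takes both signs on every interval of length $\delta$, for every $m$.
\end{dfn}

\begin{lemma}\label{lem:transverse}
Let $e:W\to\RR^d$ be a local diffeomorphism, and let $f$ be a function on $W$ with $C=f^{-1}(I)$ compact. There is $\delta>0$ with the following property. If $v$ is $\delta$-fine on $e(W)$, there is a function $\hat f$ near $C$ such that $|\hat f-f|<1/4$ and $d\hat f(e^*v)<0$ on $\{\hat f=0\}$. If $f$ has no critical points, we can arrange that an isotopy supported in $\Int C$ takes $\{f=0\}$ to $\{\hat f=0\}$.
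\end{lemma}

\begin{proof}
The construction is local at scale $\delta$, so we use $e$ as coordinates. On the $m$-th axis choose $c^m_l\in\,]l\delta,(l+1)\delta[$ with $(-1)^lv_m(c^m_l)>0$. Take a partition of unity $(\rho^m_l)_l$ which passes monotonically from $\rho^m_{l-1}=1$ to $\rho^m_l=1$ in a small neighborhood of $c^m_l$ on which $v_m\neq0$, and which is locally constant elsewhere.

For a multi-index $\mathbf l=(l_m)$, let $A_{\mathbf l}$ be the maximum of $f$ over the points $(c^m_{l'_m})_m$, where $l'_m=l_m$ if $l_m$ is even and $l'_m=l_m\pm1$ if $l_m$ is odd. Put
\[
f_\delta(x)=\sum_{\mathbf l}A_{\mathbf l}\prod_m\rho^m_{l_m}(x_m).
\]
Then $f_\delta-f=O(\delta)$. Changing an odd index to an adjacent even one does not increase $A_{\mathbf l}$. Hence $v_m\del_mf_\delta\leq0$, with equality only where $\del_mf_\delta=0$. Thus $df_\delta(v)<0$ at all regular points of $f_\delta$. Take a regular value $c$ near $0$, and put $\hat f=f_\delta-c+\eta f$ for a sufficiently small $\eta>0$.

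Suppose that $f$ has no critical points. Put $X=\sum_m\kappa(\del_mf)\del_m$, where $\kappa$ is nondecreasing and vanishes exactly on a small interval around $0$. Then $df(X)>0$ on $C$. In a region where $f$ is monotone in $x_m$, the numbers $A_{\mathbf l}$ are weakly monotone in $l_m$ in the same sense. So $df_\delta(X)\geq0$ for small $\delta$, and $d\hat f(X)>0$. The zero sets of $(1-s)f+s\hat f$ give the isotopy.
\end{proof}

We shall have no control over the thickness of the neighborhoods in which we work. The next lemma makes this harmless. For a cubical set $K$, let $E_m$ be the set of $m$-th coordinates of its vertices. Let $N(K)$ be the closed $r$-neighborhood of $K$ in the maximum norm, for a fixed $r$ much smaller than the gaps in the sets $E_m$.

\begin{lemma}\label{lem:scale}
For every $\delta>0$ there is a diagonal vector field $v$, with $v_m=0$ on $E_m$, having the following property. For each neighborhood of $K$, some diagonal diffeomorphism $g$ fixing the sets $E_m$ maps $N(K)$ into that neighborhood, and $g^*v$ is $\delta$-fine on $N(K)$.

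If $K$ is a point $y$, then any $v$ which satisfies
\begin{equation}\label{eq:germ}
v_m(y_m+x)=\exp(-1/x^2)\sin(1/x)\quad\text{for small }x
\end{equation}
has this property for all $\delta$.
\end{lemma}

\begin{proof}
We treat one coordinate and drop the index $m$. For large $l$, choose a diffeomorphism $\gamma_l$ of $\RR$ fixing $E$ as follows. It expands the $1/l$-neighborhood of each point of $E$ over its $r$-neighborhood, and $\gamma_l'\leq2$ outside the $2/l$-neighborhood of $E$. There is a continuous function $\lambda$ on $\RR\setminus E$ with $\gamma'_l\leq\lambda$ for all $l$. Choose $v$ flat at $E$, with $\lambda|v|<\delta$, and taking both signs on every interval of length $\delta/2$ for the metric $\lambda\,dx$. Assuming $\delta<r$, each $(\gamma_l)_*v$ is $\delta$-fine. Take $g=\gamma_l^{-1}$ with $l$ large.

For the last assertion, let $g$ be a homothety of small ratio centered at $y$.
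\end{proof}

The cubical cores below have the form $\del I^{n-2}\times\{0\}$ or $\del I^{p}\times\del I^q$. Replace the maximum norms by $\ell^{s}$-norms, with $s$ large and even. We obtain a smooth neighborhood $Y_0\times D^2\subset N(Y)$ of such a core $Y$, near whose boundary $a$ is homotopic to the angle function of $D^2$.

\subsection{Closed fissures}

Suppose that the two ends of a chart around $K\times J$ are joined by a tube of direction $i$ with holonomy $\exp v$, where $v_m=0$ on $E_m$. We call the union a \emph{loop} over $K$. Near it there are coordinates $(y,\theta)\in\Op(K)\times S^1$, with $J\subset S^1$, in which the foliations are defined by $d\theta$ and the forms $dy_m-\chi(\theta)v_m(y_m)d\theta$. Here $\chi\geq0$ is a fixed function of integral one supported off $J$. Thus $L^i$ is spanned by $\del_\theta+\chi v$.

\begin{prop}\label{prop:closed}
Let $N=Y_0\times D^2\subset\RR^{n-1}$, where $Y_0$ is a closed $(n-3)$-manifold. Let $\cG$ be the pull-back to $\Op(\del N)\times S^1$ of a foliation of $\del D^2\times S^1$ transverse to the second factor. There is $\delta>0$ such that, for every $v$ which is $\delta$-fine on $N$, the foliation $\cG$ extends over $N\times S^1$ transversely to $\del_\theta+\chi v$.
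\end{prop}

\begin{proof}
By (C), the lift to $\RR$ of the holonomy of $\cG$ is a product of conjugates of translations, in the group of lifts of circle diffeomorphisms. Hence $\cG$ extends, transversely to the circles, over $Y_0\times(D^2\setminus\{o_1,\dots,o_l\})\times S^1$. We can choose the extension to be defined by a closed $1$-form over a punctured disc $\Delta_s\setminus\{o_s\}$ around each $o_s$. Fix smaller discs $\Delta_s'$ around these points. For small $\delta$, the extension is transverse to $\del_\theta+\chi v$ outside the smaller discs.

By Lemma~\ref{lem:transverse}, there is a domain $A_s$ between $Y_0\times\Delta'_s$ and $Y_0\times\Delta_s$ along whose boundary $v$ points inward. Its boundary stays at a distance independent of $\delta$ from the boundaries of these two sets. Put $\sigma(\theta)=\theta-\int_0^\theta\chi$. In the coordinates
\begin{equation}\label{eq:uniform}
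y'=\exp(\sigma(\theta)v)(y),
\end{equation}
the vector field becomes $\del_\theta+v$. So it is transverse to the hypersurface $\{y'\in\del A_s\}$, which lies over $\Delta_s\setminus\Delta'_s$. Use $d\theta$ inside this hypersurface, and join the two sides by Lemma~\ref{lem:turb}.
\end{proof}

\begin{cor}\label{cor:box}
For each box fissure there is a diagonal diffeomorphism $h$, preserving $I^{n-2}\times\{0\}$, with the following property. Suppose that a tube with holonomy $h$ joins the top cap to the bottom cap and otherwise misses the body. Then the fissure can be removed by a modification arbitrarily near the body and the tube.
\end{cor}

\begin{proof}
Take $\delta$ from Proposition~\ref{prop:closed} for $Y_0\times D^2\subset N(Y)$ and the suspension of $\varphi$. Take $v$ from Lemma~\ref{lem:scale}, and put $h=\exp v$. After a change of coordinates $g$, the coordinates of the loop are defined on $N(Y)\times S^1$ and $v$ is $\delta$-fine there. Make $a$ the angle function near $Y_0\times\del D^2$ and apply the proposition. Only one foliation changes, so this is a modification.
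\end{proof}

\begin{cor}\label{cor:cut}
Let $K$ be a cubical set in the hyperplane $\{y_j=0\}\subset\RR^{n-1}$, and let $\varphi$ be supported in $\Int J$. There is a diagonal vector field $v$ with the following property. Arbitrarily near any loop over $K$ with holonomy $\exp v$, there is a modification creating no fissure, after which the orbits of $L^j$ crossing $\Op(K)\times J$ have their $J$-coordinate changed by $\varphi$, exactly as in a cut. If $K$ is a point, any $v$ satisfying \eqref{eq:germ} works for all $\varphi$.
\end{cor}

\begin{proof}
Take a smooth compact neighborhood $P\subset\Int N(K)$ of $K$ in the hyperplane. Take a tubular neighborhood $N\subset N(K)$ of $\del P$ which misses the lines through $K$ parallel to $\del_j$. Choose $\delta$ for $N$ and $\varphi$, and then choose $v$ and $g$ as in the preceding proof. In the new coordinates, cut along $P\times J$. Remove the fissure inside $N\times S^1$ by Proposition~\ref{prop:closed}.
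\end{proof}

\subsection{Round fissures}

We now consider a fissure whose core contains the circle. Let $n\geq4$, let $Y_0$ be a closed $(n-4)$-manifold, and let $Y_0\times2D^2\subset\RR^{n-2}$. Let $\varphi$ be supported in $\Int J$. Let $u$ be a vector field supported in $\Int J$ and vanishing on an interval $J_1$ whose interior contains $\supp\varphi$. On $(Y_0\times D^2)\times J\times S^1$, with coordinates $(y,t,\theta)$, consider the total foliation defined by
\begin{equation}\label{eq:round}
dy_m-v_m(y_m)d\theta,\qquad dt-u(t)d\theta,\qquad d\theta .
\end{equation}
For $t\in J_1$, replace $\ker dt$ by $\cF_{a,\varphi}$, where $a$ is the angle function of $D^2$. We call the result a \emph{round fissure}.

\begin{prop}\label{prop:round}
Given $Y_0\times2D^2$ and $\varphi$, there are $J_1$, $u$ and $\delta>0$ with the following property. For every $v$ which is $\delta$-fine on $Y_0\times2D^2$, the round fissure can be removed by a modification supported in the interior.
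\end{prop}

\begin{proof}
By (C), $\varphi$ is a product of $\gamma$ commutators of diffeomorphisms supported in the interior of a compact interval $J_1\subset\Int J$. After a homotopy of $a$ and a slight shrinking of $D^2$, we may assume that near $\del D^2$ the map $a$ depends only on the angle and vanishes outside a short arc.

\emph{The folded map.} Put $W=D^2\times I$. Embed in $W$ a surface $T$ of genus $\gamma$, consisting of a disc with $2\gamma$ bands. We require that $T$ meet $\del W$ in a slightly longer arc of $\del D^2\times\{0\}$, and that $T$ be horizontal near this arc. Immerse $T$ in $\Int 2D^2$ by a map which is the inclusion near the arc. Together with a normal coordinate of $T$, this gives an immersion
\[
G:\Op(\del W\cup T)\to\Int(2D^2\times2I)\cong\RR^3
\]
which is the identity near $\del W$.

A full twist of an embedded band changes the class of $dG$ along that band in $\pi_1(GL_3^+(\RR))=\ZZ/2$. So we can choose the embedding of $T$ such that $dG$ extends to a coframe homotopic to the standard one relative to $\del W$. By (B) and Lemma~\ref{lem:ball}(1), $G$ extends over $W$ in this homotopy class, with folds along some spheres of an annulus disjoint from $T$. Put
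\[
\hat G=\id\times G:Y_0\times W\to\RR^{n-2}\times\RR .
\]
It immerses the hypersurfaces $H_s=Y_0\times S^2\times\{s\}$ of the annulus. Orient their normal bundles continuously, so that $\del_s\hat G$ is positive at $s=0$ and $s=1$.

Near each fold, $\hat G=e(\,\cdot\,,\pm(s-s_0)^2)$ for a local diffeomorphism $e$. Apply Lemma~\ref{lem:transverse} to $e$ and a multiple of the collar coordinate, and let $\delta$ be small enough for all the folds. Choose $t_0\ll\delta$ such that the collar $T\times[-t_0,t_0]$ lies in the original domain of $G$. Identify $J$ with $[-3,3]$ so that $J_1=[-t_0,t_0]$, and choose $u$ to be $\delta$-fine on $2I$ and zero on $J_1$.

Given $v$, put $\hat v=(v,u)$. Precompose each $e$ with the diffeomorphism given by the isotopy in Lemma~\ref{lem:transverse}. With the appropriate sign of the collar coordinate, this makes $\hat v$ positively transverse to the image of every fold. During this change $\hat G$ remains an immersion on each $H_s$.

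\emph{The foliations.} On $Y_0\times W\times S^1$ consider the $n-1$ forms
\[
\omega_m=d\hat G_m-\hat v_m(\hat G_m)\,d\theta .
\]
They are independent everywhere, because $\hat v$ is transverse to the images of the folds. Each is pulled back from $\RR\times S^1$, and hence is integrable. Their common kernel $L$ is transverse to $\ker d\theta$ off the folds. Along a fold it equals $\ker d\hat G$, so it is transverse to the closed hypersurface $H_{s_0}\times S^1$. On each side of this hypersurface, one of the closed forms $\pm d\theta$ is positive on $L$. Lemma~\ref{lem:turb} gives an $n$-th foliation, transverse to $L$ and equal to $\ker d\theta$ away from the folds. The resulting total foliation agrees with \eqref{eq:round} near the boundary.

On $Y_0\times T\times J_1\times S^1$, one foliation is $\ker dt$ and all the others are tangent to $J_1$. The commutator expression for $\varphi$ defines a foliated $J_1$-bundle over $T$ with boundary holonomy $\varphi$. The group of diffeomorphisms supported in $\Int J_1$ is contractible. So we can realize this bundle on $T\times J_1$, equal to $\cF_{a,\varphi}$ near the arc and horizontal near the rest of $\del T$. Substitute its pull-back for $\ker dt$. We now have a total foliation which agrees with the round fissure near the boundary.

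\emph{The homotopy class.} Deform the hyperplane field just inserted linearly back to $\ker dt$. Do the same to the smoothing of $\cF_{a,\varphi}$ in the round fissure. These deformations agree near the boundary. So it suffices to compare the forms $\omega_m$ with the first $n-1$ forms of \eqref{eq:round}; the last member is determined up to homotopy by the orientation.

The $\omega_m$ are the components of the epimorphism $d\hat G-\hat v\,d\theta$. On the annulus, consider the normal components of $\del_s\hat G$ and $\hat v$ along $\hat G(H_s)$. They form a nonzero vector in $\RR^2$. When its first entry vanishes, its second entry is positive. It therefore avoids a ray, and it can be deformed into the half-plane of positive first entry, relative to the ends of the annulus. After this deformation, the epimorphism restricts to a coframe of $Y_0\times W$. By Lemma~\ref{lem:ball}, that coframe is homotopic to the standard one relative to the boundary. The coefficient of $d\theta$ can then be deformed freely.
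\end{proof}

Consider a corner fissure with $p\geq2$, and put $K=I^{p-1}\times\del I^q\times J$. For small $\varepsilon>0$, its coordinates give two gates $\{\pm(1+\varepsilon)\}\times K$ of direction $w_1$, which we call its \emph{side gates}. We call the sets $\{1\leq\pm w_1\leq1+\varepsilon\}\times K$ the \emph{slabs}.

\begin{cor}\label{cor:corner}
There is a diagonal diffeomorphism $h$ preserving $K$ with the following property. Suppose that a tube with holonomy $h$ joins the positive side gate to the negative one, and otherwise misses $Y\times J$ and the slabs. Then the fissure can be removed by a modification arbitrarily near $Y\times J$, the slabs and the tube.
\end{cor}

\begin{proof}
Put $Y'=\del I^{p-1}\times\del I^q\subset\RR^{n-2}$. Take a smooth neighborhood $Y_0\times2D^2\subset N(Y')$ as above, with $Y'\subset Y_0\times\Int D^2$. Choose $J_1$, $u$ and $\delta$ by Proposition~\ref{prop:round}, and $v$ by Lemma~\ref{lem:scale}. Put $h=\exp v\times\exp u$.

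The tube closes the $w_1$-interval up to a circle. At heights in $J_1$, a neighborhood of $Y\times J$, the slabs and the tube is a product $U\times J_1$. There the singular foliation is $\cF_{a,\varphi}$, with $a$ extended by zero. The slabs and the tube project to the hypersurface
\[
P=(S^1\setminus\Int I)\times I^{p-1}\times\del I^q\subset U .
\]
It is a homology from $Y$ to $S^1\times Y'$. Add to $a$ the function of a cut along $P$. With the appropriate sign, the sum has degree zero around the faces $\{\pm1\}\times I^{p-1}\times\del I^q$, and we can alter it near these faces so that it extends across their interiors. This modification changes the core into $S^1\times Y'$.

Near $Y$, the class of $a$ is dual to the collar of $Y$ in $I^p\times\del I^q$. Hence the new class is dual to the collar of $S^1\times Y'$ in $S^1\times I^{p-1}\times\del I^q$, and so it is pulled back from the complement of $Y'$. Use \eqref{eq:uniform} to replace $\chi$ by $1$, rescale by Lemma~\ref{lem:scale}, and normalize $a$. We obtain a round fissure, which Proposition~\ref{prop:round} removes.
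\end{proof}

\section{Construction of independent foliations}\label{sec:construction}

\subsection{Joining gates}

\begin{dfn}
A \emph{system of gates} consists of a compact set $Z$ containing the fissures, and finitely many pairs $(\psi,\psi')$ of gates. The two gates of a pair have the same direction and the same set $K$. All the gates are disjoint and lie in $Z$. For small $\varepsilon>0$, the \emph{collars} $\psi(K\times\,]0,\varepsilon])$ and $\psi'(K\times[-\varepsilon,0[)$ must miss $Z$.

The system is \emph{joinable} if the following holds for every choice of holonomies $h$, one for each pair. There is a modification, supported off $Z$ and creating no fissure, after which the pairs are joined by disjoint tubes with these holonomies, meeting $Z$ only at their ends.
\end{dfn}

Suppose that a pair of direction $j$ has $K=K^\flat\times[b,c]$, where the interval has direction $i$ and may be a point. Take a small $\varepsilon>0$ and slightly larger intervals $A,A'$ containing $[b,c]$ in their interiors. Consider the two \emph{pieces}
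\[
\Pi=\psi(K^\flat\times A\times\{\varepsilon\}),\qquad
\Pi'=\psi'(K^\flat\times A'\times\{-\varepsilon\}).
\]
Their four ends are gates of direction $i$, modeled on $K^\flat$ placed in the hyperplane $y_j=0$. Pair the upper end of $\Pi$ with the lower end of $\Pi'$, and the upper end of $\Pi'$ with the lower end of $\Pi$. Replace $(\psi,\psi')$ by these two pairs, and add the two collars and the two pieces to $Z$. We say that the new system is \emph{derived in direction $i$}. It does not depend on any holonomy.

\begin{lemma}\label{lem:derived}
If a derived system is joinable, then so is the original system.
\end{lemma}

\begin{proof}
Let $h=h^\flat\times h_i$ be the required holonomy. Prescribe $h^\flat$ for the first new pair. Then $\Pi$, the first tube and $\Pi'$ form a chart around $K^\flat\times J$, for an interval $J\supset A\cup A'$. Choose $\varphi$, supported in $\Int J$, which maps a neighborhood of $[b,c]\subset A$ into $A'$ by $h_i$. Let $v$ be given by Corollary~\ref{cor:cut}. Prescribe the holonomy of the second new pair so that the resulting loop has holonomy $\exp v$.

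Join the derived system, and apply Corollary~\ref{cor:cut} very near this loop. The orbits of $L^j$ leaving $\psi$ cross its collar, follow the lens from $\Pi$ to $\Pi'$, and cross the collar of $\psi'$. They form a tube with holonomy $h$. The loop misses the original set $Z$ and the other tubes, so these are not affected.
\end{proof}

If new fissures are allowed, tubes are easy to construct.

\begin{lemma}\label{lem:route}
Let $n\geq3$, and let $\psi,\psi'$ be disjoint gates of direction $j\neq1$ with $K=I^{n-1}$. Take an arc from the positive side of $\psi$ to the negative side of $\psi'$ which otherwise misses the gates and the fissures. After finitely many cuts near the arc and the collars, the gates are joined by a tube with trivial holonomy. The cuts are made along hypersurfaces tangent to $L^1$. They create only box fissures, whose bodies miss the tube.
\end{lemma}

\begin{proof}
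Fix $m\notin\{1,j\}$. A \emph{step of the first kind} is a segment of an orbit of $L^i$, with $i\neq j$, traversed in either direction. A \emph{step of the second kind} lies in a chart and consists of a positive $L^m$-segment, a negative $L^j$-segment and a positive $L^m$-segment. In a coordinate box, any point can be reached from any other by steps alternating with positive $L^j$-segments. So we can replace the arc by a path of this form which begins and ends along $L^j$ at the centers of the gates. Since $n\geq3$, we can make it embedded by inserting short steps in general position.

At a step of the second kind, make a cut of type $j$ along a thin box in the hyperplane $x_m=\text{const}$ containing the middle segment. Choose $\varphi$ to take the initial point of that segment to its final point. The step becomes one of the first kind. At each step of the first kind, make a much thinner cut of type $i$ in the leaf of $\cF^j$ containing it, again taking the initial point to the final point. Now an orbit of $L^j$ joins the centers of the gates, and it has a thin neighborhood which is a chart.

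Make $n-1$ cuts across the collar of $\psi$, one of each type $i\neq j$, which compress the cube $K$ into this neighborhood. Make $n-1$ more across the collar of $\psi'$, which expand it again and correct the holonomy. Every cut is made along a box in a leaf of $\cF^m$ or $\cF^j$, and the body of its fissure is the boundary of that box.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Hyperplane fields are integrable when $n\leq2$, and the case $k=1$ is Thurston's theorem \cite{Th3}. So we assume that $n\geq3$, that $k\geq2$, and that $M$ is connected.

When $k<n$ we use $n-k$ auxiliary foliations on a part of $M$. They can be extended along embedded arcs whose ends lie in that part. Indeed, since $M$ is oriented, positively oriented completions of $k$ independent forms at the ends of an arc extend along the arc. Moreover, a $1$-form given along an arc extends to a closed form near it, relative to given closed forms near the ends. If the arc is tangent to $\cF^2,\dots,\cF^k$ and transverse to $\cF^1$, and is tangent to $L^1$ near its ends, we can keep it tangent to $L^1$ throughout.

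\medskip\noindent\emph{Step 1: Fissures in a ball.}
Let $\omega_1,\dots,\omega_k$ define the given tuple. Triangulate $M$. For each $n$-simplex, choose $n-k$ further forms on $M$ which complete the $\omega_i$ to a positive coframe near that simplex. Apply (A) to all these forms and the $(n-1)$-skeleton. After a homotopy, the tuple is defined by a submersion $(G_1,\dots,G_k)$ outside finitely many disjoint balls. On each ball, it is part of a coframe which is the differential of an immersion near the boundary.

Apply Lemma~\ref{lem:ball}(2) in each ball, and then Lemmas~\ref{lem:hole} and~\ref{lem:caps}. The homotopy class is preserved. Indeed, the filling of a hole is homotopic to the coframe $(dx,dh+\lambda\,dt)$ for a suitable function $\lambda\geq0$, and this coframe agrees with $dG$ on the spheres.

Connect the balls along arcs to form a single ball $B$. Near $B$ we now have a fissured total foliation. Its fissures are box fissures and capped corner fissures with $p\geq2$, and their bodies lie in $\Int B$. Its first $k$ members extend to $M$, where they are defined by $G_1,\dots,G_k$ outside a slightly smaller ball $B_0$. Extend $L^1$ from $\Op(B)$ to an oriented line field $\zeta$, tangent to $\cF^2,\dots,\cF^k$ and positively transverse to $\cF^1$.

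\medskip\noindent\emph{Step 2: The rings.}
Remove from $B_0$ small disjoint open neighborhoods of the bodies, and call the remaining compact set $C$. Along $\zeta$, the function $G_1$ increases outside $B_0$, and the coordinate $x_1$ increases near each body. So a half-orbit which eventually avoids $C$ must run into a fissure. Fissures have codimension two, and these orbits fill a set of measure zero. Thus almost every orbit returns to $C$ indefinitely, in both directions.

Cover $C$ by the interiors of finitely many coordinate boxes in $\Int B$ which miss the bodies. In each box choose a plate $x_1=\text{const}$. Choose the plates in distinct leaves of $\cF^1$, so that they are disjoint, and thicken them slightly to charts of $I^n$. Almost every orbit meets the interiors of the thickened plates, in both directions.

Use Lemma~\ref{lem:route} to join the thickened plates cyclically in direction $n$. This gives a \emph{ring} $R=I^{n-1}\times S^1$ carrying the product total foliation. Fix an arc $J_0\subset S^1$, numbers $-1<c_1<\dots<c_n<1$, and a small $\eta>0$. For $2\leq j\leq n-1$, close up the box
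\[
\{|x_1-c_j|\leq\eta,\ x_n\in J_0\}\subset R
\]
in direction $j$ by a tube outside $R$. This gives a ring $R_j$. We construct the tubes one at a time in $\Int B$, avoiding the bodies, plates and tubes already present, whose complement is connected. The cuts are tangent to $L^1$. By ($*$), almost every orbit of $\zeta$ still meets $R$ in both directions.

In each ring, reserve $n-1$ disjoint cross-sections, slightly enlarged and away from the other rings. Regard them as cuts with $\varphi=\id$, one of each type other than the direction of the ring. Their boundaries are the bodies of further box fissures. Their monodromies will be chosen in Step~4.

\medskip\noindent\emph{Step 3: Reduction to points.}
Form a system of gates from the caps of all box fissures, including those of Step~2, and the side gates of all remaining corner fissures. The set $Z$ consists of the bodies of the box fissures, together with the sets $Y\times J$ and the slabs of the corner fissures. All the derivations below are made very near the bodies, and hence away from the rings.

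Derive the side gates in the directions $w_2,\dots,w_p$, and then in the direction of $J$. The resulting gates have the form $\{w\}\times\del I^q\times\{t\}$, with $w$ near a vertex of $I^p$ and $t$ near $\del J$. Since the fissure is capped, we can enlarge them to the gates $\{w\}\times I^q\times\{t\}$, which we add to $Z$. Tubes joining the enlarged gates restrict to tubes joining the smaller ones. Now all gates are boxes, and we derive until all are points.

Let the slabs and the collars of the first derivation have a common length $\varepsilon$. All other parts of $Z$ have codimension at least two. Changing $\varepsilon$ translates all later pieces and collars in the coordinates of the fissure, and these sets also make sense for $\varepsilon=0$. We make the following choices with $\varepsilon=0$.

Call a point outside $R$ \emph{good} if its orbit, in each direction, first meets $R$ in the interior of a face $x_1=\pm1$. The arc of the orbit between these two meeting points is its \emph{chord}. Good points form an open set of full measure in the complement of $R$. The chord of almost every point misses any given finite union of submanifolds of codimension at least two and of hypersurfaces tangent to $\zeta$.

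Derive all gates successively in the directions $n,n-1,\dots,1$, after a preliminary derivation in direction $1$ for gates of direction $n$. The ends of the pieces are free parameters, which move each resulting gate in all directions. So we can make all gates good. Surround them by disjoint coordinate boxes, so small that a chord meets each box in at most one segment. Inside these boxes, derive once more in the directions $n,n-1,\dots,1$. The last pieces are segments $\sigma$ of orbits of $\zeta$, and the gates are their ends. For almost all parameters, the following hold.
\begin{enumerate}
\item The chord through $\sigma$ meets $Z$ only in $\sigma$, and it misses the reserved cross-sections.
\item On each face $x_1=\pm1$ of $R$, the ends of these chords have distinct coordinates $x_2$.
\end{enumerate}
Inside the box containing $\sigma$, condition (1) is clear in coordinates. The part of $Z$ outside that box does not depend on the parameters inside it, so there (1) follows from Fubini's theorem. For (2), the coordinate $x_2$ of $\sigma$ is governed by a parameter which moves none of the other segments $\sigma$. Since $\zeta$ is tangent to $\cF^2$, the coordinate $x_2$ at either end of its chord is a strictly monotone function of this parameter.

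Conditions (1) and (2) persist for small $\varepsilon>0$, and we fix such an $\varepsilon$. Move $\del B$ slightly to make it transverse to the chords. Extend the auxiliary foliations along the parts of the chords outside $B$, so that the chords are orbits of $L^1$. From now on we work in a neighborhood of $B$ and the chords.

\medskip\noindent\emph{Step 4: Joining the points.}
Index the pairs of point gates by $\alpha$. Follow the chord forward from the first gate of the pair to a point $P_\alpha$ of the face $x_1=-1$ of $R$. Follow the chord backward from the second gate to a point $Q_\alpha$ of the face $x_1=1$. Choose distinct generic values $r_\alpha\in\Int J_0$. Join $P_\alpha$ to $Q_\alpha$ by a polygonal path in $R$ which rises in direction $1$ and makes the following horizontal moves:
\begin{itemize}
\item at level $c_1$, it changes $x_n$ to $r_\alpha$;
\item at level $c_j$, for $2\leq j\leq n-1$, it changes $x_j$ to $x_j(Q_\alpha)$;
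\item at level $c_n$, it changes $x_n$ to $x_n(Q_\alpha)$.
\end{itemize}
Each move lies on a closed orbit of $L^n$ in $R$, or of $L^j$ in $R_j$. By (2) and the choice of the $r_\alpha$, these circles are disjoint, and each meets only its own path. They miss $Z$. They also miss the chords. This is clear for the circles in $R$. In $R_j$ it holds because $x_n$ takes only countably many values on the chords and the $r_\alpha$ are generic.

For each ring, choose a diagonal vector field $v$ on its cross-section which satisfies \eqref{eq:germ} at these finitely many circles, and whose components are supported in $\Int I$. Give the reserved cuts the monodromies $\exp v_m$, using thin lenses which miss the chords and the pieces. This changes neither $Z$, nor the gates, nor the chords. Each circle is now a loop over a point with holonomy $\exp v$. All the fissures and their monodromies are now fixed.

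We claim that the system of point gates is joinable. At each circle, apply Corollary~\ref{cor:cut} in the hyperplane $x_1=\text{const}$, with a diffeomorphism $\varphi$ which takes the beginning of the move to its end. The corollary allows every $\varphi$, because $v$ satisfies \eqref{eq:germ}. We obtain disjoint orbits of $L^1$ joining the pairs of gates. The holonomy along such an orbit is a diagonal germ. For each $m\neq1$, its $m$-th component is a composition in which the germ of a diffeomorphism $\varphi$ for a move in direction $m$ appears exactly once. That germ is arbitrary, so every holonomy can be realized. This proves the claim.

\medskip\noindent\emph{Step 5: Conclusion.}
By repeated use of Lemma~\ref{lem:derived}, the system of caps and side gates is joinable. Join it with the holonomies given by Corollaries~\ref{cor:box} and~\ref{cor:corner}. These corollaries then remove all the fissures, by modifications with disjoint supports.

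We obtain a total foliation near $B$ and the chords. Every change has been a modification with compact support in this neighborhood. Hence its first $k$ members, extended by $\ker dG_1,\dots,\ker dG_k$, form an independent $k$-tuple of foliations on $M$ in the given homotopy class. \qed

\begin{thebibliography}{99}

\bibitem{Ad}
J.~F. Adams.
\newblock Vector fields on spheres.
\newblock {\em Ann. of Math. (2)}, 75:603--632, 1962.

\bibitem{ADN}
M.~Asaoka, E.~Dufraine and T.~Noda.
\newblock Homotopy classes of total foliations.
\newblock {\em Comment. Math. Helv.}, 87:271--302, 2012. Section numbers refer to arXiv:0706.1879.

\bibitem{Ba}
A.~Banyaga.
\newblock {\em The structure of classical diffeomorphism groups}.
\newblock Kluwer, Dordrecht, 1997.

\bibitem{El}
Y.~Eliashberg.
\newblock On singularities of folding type.
\newblock {\em Math. USSR Izv.}, 4:1119--1134, 1970.

\bibitem{EM}
Y.~Eliashberg and N.~Mishachev.
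\newblock {\em Introduction to the $h$-principle}, volume~48 of {\em Graduate Studies in Mathematics}.
\newblock American Mathematical Society, Providence, RI, 2002.

\bibitem{Ha}
D.~Hardorp.
\newblock All compact orientable three dimensional manifolds admit total foliations.
\newblock {\em Mem. Amer. Math. Soc.}, 26(233), 1980.

\bibitem{Hi}
M.~W. Hirsch.
\newblock Immersions of manifolds.
\newblock {\em Trans. Amer. Math. Soc.}, 93:242--276, 1959.

\bibitem{Me1}
G.~Meigniez.
\newblock Regularization and minimization of Haefliger structures of codimension one.
\newblock {\em J. Differential Geom.}, 107:157--202, 2017. arXiv:0904.2912.

\bibitem{Me2}
G.~Meigniez.
\newblock Quasi-complementary foliations and the Mather--Thurston theorem.
\newblock {\em Geom. Topol.}, 25:643--710, 2021. arXiv:1808.02377.

\bibitem{Ph}
A.~Phillips.
\newblock Submersions of open manifolds.
\newblock {\em Topology}, 6:171--206, 1967.

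\bibitem{Si}
E.~Silberstein.
\newblock Multifoliations on $M^n\times S^1$ where $M^n$ is a stably parallelizable manifold.
\newblock {\em Proc. London Math. Soc. (3)}, 35, 1977.

\bibitem{TS}
I.~Tamura and A.~Sato.
\newblock On transverse foliations.
\newblock {\em Inst. Hautes \'Etudes Sci. Publ. Math.}, 54:205--235, 1981.

\bibitem{Th1}
W.~P. Thurston.
\newblock Foliations and groups of diffeomorphisms.
\newblock {\em Bull. Amer. Math. Soc.}, 80:304--307, 1974.

\bibitem{Th3}
W.~P. Thurston.
\newblock Existence of codimension-one foliations.
\newblock {\em Ann. of Math. (2)}, 104:249--268, 1976.

\bibitem{Wi}
F.~W. Wilson.
\newblock On the minimal sets of non-singular vector fields.
\newblock {\em Ann. of Math. (2)}, 84:529--536, 1966.

\bibitem{Wo}
J.~W. Wood.
\newblock Foliations on $3$-manifolds.
\newblock {\em Ann. of Math. (2)}, 89:336--358, 1969.

\end{thebibliography}

\end{document}
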